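\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\EE{\mathbb E}\def\PP{\mathbb P}
\def\HH{\mathcal H}\def\FF{\mathcal F}\def\WW{\mathcal W}
\def\SSS{\mathcal S}\def\En{\mathcal E}
\def\dv{\operatorname{div}}\def\Var{\operatorname{Var}}\def\Cov{\operatorname{Cov}}
\def\one{\mathbf 1}

\begin{document}
\title{Discontinuity of the Kosterlitz-Thouless Line for the\\
Two Dimensional Coulomb Gas\\ with a Background Charge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two dimensional lattice Coulomb gas in a uniform background of
density $f$, i.e.\ the Villain model in a magnetic flux $f$. We prove that the
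stiffness of every translation invariant Gibbs state vanishes when
$C\ln(1/f)\le\beta\le[Cf\ln(1/f)]^{-1}$. Hence the Kosterlitz-Thouless
temperature, which is positive at $f=0$, is at most $Cf\ln(1/f)$ for small
$f>0$. This is the discontinuity at zero flux predicted by Teitel and
Jayaprakash, with the predicted rate up to the logarithm.
\end{abstract}
\tableofcontents

\section{Introduction}
Much of the experimental evidence for the Kosterlitz-Thouless (KT) transition
comes from superconducting films and arrays of Josephson junctions. Their
vortices form a two dimensional Coulomb gas. According to Berezinskii,
\cite{Be}, and Kosterlitz and Thouless, \cite{KT}, at low temperature this gas
is in a \emph{dipole phase}: its dielectric constant is finite, so that the
sample has positive \emph{stiffness} and superconducts. A transverse magnetic
field of $f$ flux quanta per plaquette adds a uniform background charge $-f$,
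and forces an excess density $f$ of positive vortices.

In 1983 Teitel and Jayaprakash, \cite{TJ}, argued that the transition
temperature $T_c(f)$ is a discontinuous function of the field, at most of order
$1/n$ when $f$ is a fraction with denominator $n$. In particular $T_c(f)$ should
tend to zero as $f\to0$, although $T_c(0)>0$. The simulations of Franz and
Teitel, \cite{FT}, and of Hattel and Wheatley, \cite{HW}, found that $T_c(f)$
vanishes linearly in $f$ and identified the mechanism. Dilute vortices form a
crystal. Above a temperature of order $f$ the crystal unpins from the underlying
lattice, and a charged crystal that slides is a conductor.

The rigorous theory has been developed at $f=0$. Fr\"ohlich and Spencer,
\cite{FS}, proved the existence of the dipole phase. Dimock and Hurd, \cite{DH},
studied it by the renormalization group, and Falco, \cite{Fa}, constructed the
pressure along the KT line at small activity. Later works gave quantitative
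bounds on vortex fluctuations, \cite{GS}, the scaling limit of the dual height
function, \cite{BPR}, Debye screening outside the KT phase, \cite{DL}, and the
asymptotics of spin correlations, \cite{PW}. The preprints \cite{OA} establish
the universal value $8\pi$ at the transition and the essential singularity of
the XY model. These works use positive dual weights, correlation inequalities,
or expansions about the vacuum. For $f\ne0$ the dual weights are complex and the
gas is strongly coupled at the distance $f^{-1/2}$ between vortices. I know of
no previous rigorous result showing that $T_c(f)\to0$.

The closest results concern the one-component plasma in the continuum, whose
charge fluctuations are those of a conductor at every temperature, \cite{LS},
\cite{BBNY}. The proofs use infinitesimal displacements of the particles. On a
lattice there are no such displacements, and the conclusion is expected to be
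false when $\beta f$ is large.

In this paper we prove that $T_c(f)\le Cf\ln(1/f)$ for every small $f>0$,
rational or not. Charges of both signs and of all magnitudes are allowed, and
nothing is assumed about the crystal. We first show that lattice displacements
imitate a sliding motion well enough to make the stiffness very small. We then
show that a very small stiffness is exactly zero, because vortex pairs unbind.

This does not settle the whole conjecture of \cite{TJ}. We do not treat fluxes
far from the integers, nor the cosine interaction, and the logarithm should not
be there. The stiffness should also vanish at temperatures above
$1/\ln(1/f)$, where thermal dipoles outnumber the vortices due to the field;
our proof does not cover that range.

\section{Definitions and Results}
We describe the gas by its electric field, which makes the interaction local,
\cite{MR}. A \emph{flow} $E$ assigns a real number $E_i(x)$ to the edge from
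$x\in\Z^2$ to $x+e_i$, $i=1,2$. Vectors of $\R^2$ are identified with constant
flows. Set $\nabla_i\varphi(x)=\varphi(x+e_i)-\varphi(x)$,
$\dv E(x)=\sum_i[E_i(x)-E_i(x-e_i)]$ and $\Delta=\dv\nabla$. We write
$(\cdot,\cdot)$ and $|\cdot|$ for the $\ell^2$ product and norm.

A configuration is a flow whose \emph{charges} $q_x=\dv E(x)+f$ are integers.
For inverse temperature $\beta>0$ and activity $z=e^{-\mu}\in(0,1]$, its formal
weight is $e^{-\HH(E)}$, where
\begin{equation}\label{ham}
\HH(E)=\frac\beta2|E|^2+\mu\sum_xq_x^2\;.
\end{equation}
Integrating out the divergence-free part of $E$ leaves the usual Coulomb energy
$\frac\beta2(q-f,(-\Delta)^{-1}(q-f))$. For $z=1$ this is the Villain model with
flux $f$ and inverse temperature $\beta/4\pi^2$, in gauge invariant variables.

A \emph{Gibbs state} is a translation invariant law on configurations, with
finite second moments, that satisfies the DLR equations: given $E$ outside a
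finite set of edges, its law on that set is proportional to $e^{-\HH}$ times the
Haar measure on the coset of allowed values. Equivalently, for every finitely
supported flow $u$ with integer divergence and every $F\ge0$,
\begin{equation}\label{cm}
\EE\big[F(E+u)\,e^{-\HH(E;u)}\big]=\EE[F(E)]\;,
\end{equation}
where $\HH(E;u)=\beta(E,u)+\frac\beta2|u|^2+2\mu(q,\dv u)+\mu|\dv u|^2$ is the
change of energy. Gibbs states arise as limits of periodic measures with
$f_L\to f$. If $\dv u=0$, \eqref{cm} applied to the real multiples of $u$ shows
that
\begin{equation}\label{gauss}
(E,u)\ \text{ is a centered Gaussian variable of variance }\ |u|^2/\beta\;.
\end{equation}

An \emph{$\ell$-block} $B$ is a square of $\ell^2$ sites. Let $\omega_B(x,i)$ be
half the number of endpoints of the edge $(x,i)$ that lie in $B$. Call the edge
\emph{interior} if $\omega_B=1$, and let $\FF_B$ be generated by $E$ on all the
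other edges of $\Z^2$. Define
\begin{equation}\label{defh}
P_B=\sum_{x,i}\omega_B(x,i)E_i(x)\,e_i\;,\qquad
h_B=\beta I-\frac{\beta^2}{\ell^2}\Cov(P_B\,|\,\FF_B)\;.
\end{equation}
Up to an $\FF_B$-measurable term, $-P_B$ is the dipole moment
$\sum_{x\in B}xq_x$. The \emph{stiffness} of the state is the $2\times2$ matrix
$$
\Upsilon=\lim_{\ell\to\infty}\EE[h_B]\;.
$$
The limit exists by Lemma \ref{basic} below. Thus $\Upsilon/\beta$ is the inverse
dielectric tensor. In the Villain language, $\Upsilon$ is proportional to the
helicity modulus for a twist of the boundary spins.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. If $0<z\le1$,
$0<f\le1/C_0$ and
\begin{equation}\label{window}
C_0\ln\frac1{fz}\le\beta\le\frac1{C_0\,f\ln(1/f)}\;,
\end{equation}
then every Gibbs state has $\Upsilon=0$. Moreover, for every
$\varphi\in C_c^\infty(\R^2)$,
\begin{equation}\label{SL}
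\liminf_{L\to\infty}\Var\Big(\sum_xq_x\varphi(x/L)\Big)\ge
\frac1\beta\int|\nabla\varphi|^2\;.
\end{equation}
\end{theorem}

The right side of \eqref{SL} is the Stillinger-Lovett value for a conductor,
\cite{SL}. Define the KT temperature as the end of the low temperature dipole
phase: $T_c(f,z)$ is the supremum of the $T\ge0$ such that, for every $\beta>1/T$,
some Gibbs state has $\Upsilon\neq0$. Taking the largest $\beta$ in
\eqref{window} gives the following.

\begin{corollary}
For every $z\in(0,1]$ and all sufficiently small $f>0$,
$$
T_c(f,z)\le C_0\,f\ln(1/f)\;.
$$
\end{corollary}

\begin{remark}
On the other hand $T_c(0,z)>0$. Indeed, for $f=0$ and large $\beta$ there is a
Gibbs state with $\Var\,(q,\varphi)\le|\nabla\varphi|^2/2\beta$. For $z=1$ this is,
by Poisson summation, the lower bound of \cite{FS} on the variance of the integer
valued free field (see also \cite{GS}). Lowering $z$ lowers the variance,
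\cite{RS}. By \eqref{varb} below, that state has $\Upsilon\ne0$. So $T_c$ is
discontinuous at $f=0$.
\end{remark}

\section{Strategy of the Proof}
Inequalities between matrices are meant in the sense of quadratic forms. We
begin with general properties of the stiffness, valid for all $\beta$, $z$, $f$.

\begin{lemma}\label{basic}
In any Gibbs state $\Upsilon$ exists, and $0\le\Upsilon\le\EE[h_B]$ for every
block $B$. For $\varphi\in C^\infty_c(\R^2)$,
\begin{equation}\label{varb}
\liminf_{L\to\infty}\Var\Big(\sum_xq_x\varphi(x/L)\Big)\ge
\frac1{\beta^2}\int\nabla\varphi\cdot(\beta I-\Upsilon)\nabla\varphi\;.
\end{equation}
If the state is ergodic, then $\EE\|h_B-\Upsilon\|\to0$ as $\ell\to\infty$.
\end{lemma}

The proof is in Sec.\ \ref{s4}. The next result, also valid for all parameters,
says that the stiffness cannot be small without being zero.

\begin{theorem}\label{gap}
There is an absolute constant $c_*>0$ such that an ergodic Gibbs state with
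$\|\Upsilon\|\le c_*$ has $\Upsilon=0$.
\end{theorem}

This is the criterion of Nelson and Kosterlitz, \cite{NK}, with a non-optimal
constant in place of $8\pi$. In Sec.\ \ref{s5} we derive it from the
energy-entropy argument of \cite{KT}. We make that argument rigorous with the
truncated second moment method of multiplicative chaos, \cite{Ka}, \cite{Ber}.

It remains to make the stiffness small. The lower bound on $\beta$ in
\eqref{window} removes the negative charges and keeps the positive ones apart.

\begin{lemma}\label{freeze}
There are absolute constants $c,c_1>0$ such that, under the hypotheses of
Theorem \ref{main}, the following holds with probability at least
$1-e^{-c_1\beta}$. Either $q_0=0$, or $q_0=1$ and $q_y=0$ for
$0<|y|\le cf^{-1/2}$.
\end{lemma}

The proof, in Sec.\ \ref{s6}, rests on the maximum principle. The upper bound on
$\beta$ lets each charge vibrate over $(\beta f)^{-1/2}\gg\sqrt{\ln(1/f)}$
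lattice spacings. A finite difference of order $\ln(1/f)$ in its position then
behaves like a derivative, up to a high power of $f$. In Sec.\ \ref{s7} we sum
these differences over all charges, as a substitute for the generator of
translations, and obtain the central estimate.

\begin{theorem}\label{slide}
Under the hypotheses of Theorem \ref{main}, every Gibbs state has
$\|\Upsilon\|\le f^{10}$.
\end{theorem}

Almost every ergodic component of a Gibbs state is a Gibbs state. By Theorems
\ref{slide} and \ref{gap} its stiffness vanishes, if $C_0$ is large. By the DLR
equations $h_B$ is the same function of $E$ in all states, and
$0\le\EE[h_B]\le\beta I$ in each of them. Dominated convergence gives
$\Upsilon=0$, and \eqref{SL} follows from \eqref{varb}. This proves Theorem
\ref{main}.

Below, $C$ denotes absolute constants independent of $C_0$. Constants written
$C_\ell$ or $O_\ell$ may depend on $\ell$, $\beta$, $z$ and $f$.

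\section{Block Free Energies}\label{s4}
Given a finite family of disjoint blocks, let $X$ be the restriction of $E$ to
the edges that are interior to none of them. Conditionally on $X$ the blocks are
independent, and each has the same law as conditionally on $\FF_B$. For any real
flow $E$ put
$$
\HH_B(E)=\frac\beta2\sum_{x,i}\omega_B(x,i)E_i(x)^2+\mu\sum_{x\in B}(\dv E(x)+f)^2\;.
$$
For any real flow $v$ put
$$
W_B(X;v)=-\ln\frac{\int e^{-\HH_B(E+v)}\,dE}{\int e^{-\HH_B(E)}\,dE}\;,
$$
where $dE$ is the Haar measure on the interior values allowed by $X$. We use
three facts.
\begin{itemize}
\item[a)] If $u$ has integer divergence, a change of variables gives
\begin{equation}\label{coc}
W_B(X;u+v)=W_B(X;u)+W_B(X+u;v)\;.
\end{equation}
\item[b)] The second and third derivatives of $W_B$ in $v$ are bounded by
$C_\ell$, uniformly in $X$ and $v$. Indeed, we integrate a Gaussian function over
a coset of a fixed cocompact subgroup. After completing the square, $W_B$ is a
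quadratic polynomial plus a smooth periodic function of an affine function of
$v$.
\item[c)] Along constant flows, the gradient and the Hessian of $W_B$ at $v=0$
are
$$
J_B(X)=\beta\,\EE[P_B|X]\;,\qquad H_B(X)=\ell^2h_B\;.
$$
\end{itemize}

\begin{proof}[Proof of Lemma \ref{basic}]
Let $g_B=\ell^{-2}\Cov(P_B|\FF_B)$ and $\bar g_\ell=\EE[g_B]$. Let
$U\in C_c^\infty(\R^2,\R^2)$, and let $u^L$ be flows supported in a disc of radius
$O(L)$ with $u_i^L(x)=L^{-1}U_i(x/L)+O(L^{-2})$. Cover the support with a paving
by $\ell$-blocks. The variance of $(E,u^L)$ is at least the mean of its
conditional variance given $X$, which is a sum over blocks. Hence
\begin{equation}\label{varU}
\liminf_{L\to\infty}\Var\,(E,u^L)\ge\int U\cdot\bar g_\ell\,U\;.
\end{equation}
If $U=\nabla^\perp\varphi$, we can choose $u^L$ divergence-free, and by
\eqref{gauss} the left side is $\beta^{-1}\int|U|^2$. Letting $\varphi$ oscillate
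rapidly in an arbitrary direction, we find $\bar g_\ell\le\beta^{-1}I$.

Now let $\Lambda$ be an $L$-block. For each of the $\ell^2$ pavings of $\Z^2$ by
$\ell$-blocks, keep the blocks contained in $\Lambda$ and condition on $X$.
Averaging the law of total covariance over the pavings gives
\begin{equation}\label{super}
g_\Lambda\ge\EE\Big[L^{-2}\sum_{B\subset\Lambda}g_B\,\Big|\,\FF_\Lambda\Big]\;,
\end{equation}
where the sum runs over all $\ell$-blocks in $\Lambda$. So, for each $w\in\R^2$,
$w\cdot\bar g_\ell w$ converges to its supremum. Therefore $\bar g_\ell$ has a
limit $\bar g$ with $\bar g_\ell\le\bar g\le\beta^{-1}I$, and
$\Upsilon=\beta I-\beta^2\bar g$. Since $(q-f,\varphi)=-(E,\nabla\varphi)$,
\eqref{varU} gives \eqref{varb}.

In an ergodic state the right side of \eqref{super} tends to $\bar g_\ell$ in
$L^1$. The difference of the two sides is a nonnegative matrix whose mean trace
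tends to $\operatorname{tr}(\bar g-\bar g_\ell)$. As $\ell$ is arbitrary,
$g_\Lambda\to\bar g$ in $L^1$.
\end{proof}

\section{Unbinding of Vortex Pairs}\label{s5}
We prove Theorem \ref{gap}. Suppose that $0<\upsilon:=\|\Upsilon\|\le c_*$, and
let $w$ be a unit vector with $\Upsilon w=\upsilon w$. By Lemma \ref{basic},
$\varepsilon_\ell:=\EE\|h_B-\Upsilon\|\to0$. Take $\ell$ large and then a much
larger multiple $L$ of $\ell$. Pave an $L$-block $\Lambda$ with $\ell$-blocks, and
define $X$ as in Sec.\ \ref{s4}. Set
$$
S(X)=\sum_Bw\cdot J_B-\EE\Big[\sum_Bw\cdot J_B\,\Big|\,\FF_\Lambda\Big]\;,\qquad
A=\{S\ge\upsilon L/16\}\;.
$$
Since $P_\Lambda=\sum_BP_B$, the law of total covariance gives
$$
\EE[S^2]=L^2\,w\cdot(\EE[h_B]-\EE[h_\Lambda])w\le L^2\varepsilon_\ell\;.
$$
Thus
\begin{equation}\label{Asmall}
\PP(A)\le256\,\varepsilon_\ell/\upsilon^2\;.
\end{equation}
We shall contradict this by producing $A$ with a pair of distant charges.

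\subsection{The Field of a Pair}
Measure positions from the center of $\Lambda$. Let $x$ and $y$ be sites in the
discs of radius $L/16$ about $-Lw/8$ and $Lw/8$, respectively. On the disc
$|\xi|\le L/4$ define
$$
U(\xi)=\frac1{2\pi}\Big[\frac{\xi-x}{|\xi-x|^2}-\frac{\xi-y}{|\xi-y|^2}\Big]\;.
$$
Away from the segment $[x,y]$ this field has a bounded, single valued stream
function. Cutting that function off smoothly extends $U$ to a field supported in
$|\xi|\le L/3$, with divergence $\delta_x-\delta_y$. Then $\int U=y-x$. At distance
$s$ from $\{x,y\}$ we have $|U|\le C/s$ and $|\nabla U|\le C/s^2$.

Let $u=u^{xy}$ be the flow given by the fluxes of $U$ through the dual edges. It
is supported on interior edges of $\Lambda$, and $\dv u=\delta_x-\delta_y$. Let
$u_B\in\R^2$ be the average of $U$ over the dual cells of $B$, and let
$r_B=\ell+\operatorname{dist}(B,\{x,y\})$. Then
\begin{equation}\label{ub}
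\ell^2\sum_Bu_B=y-x\;,\qquad|u_B|\le\frac C{r_B}\;,\qquad
|u-u_B|\le\frac{C_\ell}{r_B^2}\ \text{ on the edges touching }B\;.
\end{equation}

\subsection{First Moment}
The shift $X\mapsto X+u$ does not change $\FF_\Lambda$-measurable functions. By
a), b), c) and \eqref{ub},
$$
S(X+u)-S(X)=\sum_Bw\cdot H_Bu_B+O_\ell(\ln L)\;.
$$
If $H_B$ is replaced by $\ell^2\Upsilon$, the sum becomes
$\upsilon\,w\cdot(y-x)\ge\upsilon L/8$. The replacement costs at most
$CL\varepsilon_\ell$ in $L^1$.

Let $G_{xy}$ be the set of $X$ such that $X+u\in A$ and
\begin{equation}\label{maxi}
\sum_{B:\,r_B\le s}\|H_B(X)\|\le C_1\upsilon s^2\qquad\text{for all }s>0\;.
\end{equation}
For large $\ell$ we have $\EE\|H_B\|\le2\upsilon\ell^2$. By the maximal ergodic
inequality for the translations $\ell\Z^2$, \eqref{maxi} has probability at least
$3/4$ for a suitable absolute constant $C_1$. By the inequalities of Chebyshev and
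Markov, $\PP(G_{xy})\ge1/2$ if $\ell$ and then $L$ are large.

Put $\WW(X;u)=\sum_BW_B(X;u)$. Conditioning \eqref{cm} on $X$ gives
\begin{equation}\label{cmX}
\EE\big[F(X+u)e^{-\WW(X;u)}\big]=\EE[F(X)]\;,
\end{equation}
and the same holds for $-u$. Let $\langle\cdot\rangle$ denote the uniform average
over the positions of the pair, and define
$$
Z(X)=\Big\langle e^{-\WW(X;-u)}\,\one\{X-u\in G_{xy}\}\Big\rangle\;.
$$
Then $Z$ vanishes outside $A$, and $\EE[Z]=\langle\PP(G_{xy})\rangle\ge1/2$.

\subsection{Second Moment}
Let primes refer to a second pair $x',y'$. Using \eqref{cmX} twice, and then
\eqref{coc},
$$
\EE[Z^2]=\Big\langle\EE\Big[e^{\sum_B\Theta_B}\,
\one\{X+u'\in G_{xy}\}\,\one\{X+u\in G_{x'y'}\}\Big]\Big\rangle\;,
$$
where
\begin{align*}
\Theta_B&=W_B(X;u+u')-W_B(X;u)-W_B(X;u')\\
&=\int_0^1\!\!\int_0^1\nabla^2W_B(X;su+tu')[u,u']\,ds\,dt\;.
\end{align*}
Let $d=\ell+\operatorname{dist}(\{x,y\},\{x',y'\})$, and consider a block with
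$r_B\le r'_B$. Then $r_B'\ge\max(r_B,d/4)$. By \eqref{coc}, the Hessian of
$W_B(X;\cdot)$ at $u'$ is the Hessian of $W_B(X+u';\cdot)$ at $0$. So b) and
\eqref{ub} give
$$
|\Theta_B|\le\frac{C\,\|H_B(X+u')\|}{r_B\max(r_B,d)}+\frac{C_\ell}{r_B^2\max(r_B,d)}\;.
$$
We sum over dyadic ranges of $r_B$, using \eqref{maxi} for $X+u'$. The blocks with
$r_B>r_B'$ are treated in the same way, using the second indicator. The result is
$$
\sum_B\Theta_B\le C_2\upsilon\ln(eL/d)+C_\ell\,d^{-1/2}\;,
$$
with $C_2$ absolute. Choose $c_*=1/C_2$. The average $\langle eL/d\rangle$ is
bounded by an absolute constant, and the part of it that comes from $d\le\sqrt L$
tends to zero. Hence $\limsup_{L\to\infty}\EE[Z^2]\le C_3$, with $C_3$ independent
of $\ell$. By the Cauchy-Schwarz inequality,
$$
\liminf_{L\to\infty}\PP(A)\ge\frac1{4C_3}\;.
$$
For large $\ell$ this contradicts \eqref{Asmall}. \qed

\section{Electrostatic Estimates}\label{s6}
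From now on we assume the hypotheses of Theorem \ref{main}, with $C_0$ large. Let
$a$ be the potential kernel of $\Z^2$, normalized by $\Delta a=\delta_0$ and
$a(0)=0$. Then $a(e_i)=1/4$ and $a(x)=\frac1{2\pi}\ln|x|+{\rm const}+o(1)$. The
function $\nabla_ia$ vanishes at infinity and is harmonic outside $\{0,-e_i\}$. By
the strong maximum principle,
\begin{equation}\label{strict}
|a(x)-a(y)|<1/4\qquad\text{for neighbors }x,y\neq0\;.
\end{equation}
For these facts, and for the Harnack and gradient estimates, see \cite{LL}.

\subsection{The Potential}
Formula \eqref{cm} with $F=1$ and $u=\pm\nabla\delta_0$ gives
$\EE[e^{\pm\beta\zeta_0}]=e^{2\beta+20\mu}$ for the field
$\zeta=(1-\frac{2\mu}\beta\Delta)(q-f)$. The inverse of $1-\frac{2\mu}\beta\Delta$
is a probability kernel, and $\beta\ge20\mu$. By Jensen's inequality,
\begin{equation}\label{qmom}
\EE[e^{\pm\beta q_0}]\le e^{4\beta}\;.
\end{equation}
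In particular $\EE[q_0^4]\le C$.

For an integer $R$ let $T_R=(1+\Delta/8)^R$, and define on flows
$$
\Pi_R=T_R+\nabla\,\frac{1-T_R}{\Delta}\,\dv\;.
$$
The fraction is a polynomial in $\Delta$. So $\Pi_R$ is a self-adjoint convolution
of finite range that preserves the divergence. Its Fourier multiplier has norm at
most one and is the identity at $k=0$. For $k\ne0$ it tends, as $R\to\infty$, to
the projection onto gradients. By the spectral theorem $\Pi_RE$ converges in
$L^2(\PP)$ to a curl-free flow $-\nabla\Phi$, with $-\Delta\Phi=q-f$.

For a finitely supported $\rho:\Z^2\to\Z$ with zero sum, set
$$
\En(\rho)=(\rho,\Phi)-\tfrac12\sum_{x,y}\rho_x\rho_y\,a(x-y)\;.
$$
Choose a finitely supported flow $b$ with $\dv b=\rho$. Apply \eqref{cm} with
$u=\Pi_Rb$ and let $R\to\infty$. Fatou's lemma gives
$\EE\exp[-\beta\En(\rho)-2\mu(q,\rho)-\mu|\rho|^2]\le1$. By the Cauchy-Schwarz
inequality and \eqref{qmom},
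\begin{equation}\label{tail}
\EE\big[e^{-\beta\En(\rho)/2}\big]\le z^{-24}\qquad\text{if }\|\rho\|_1\le4\;.
\end{equation}

\subsection{Stable Configurations}
Say that $\Phi$ is \emph{$\delta$-stable} if $\En(\rho)\ge-\delta$ for all $\rho$
as above with $\|\rho\|_1\le4$ and support in $\{|x|\le1/f\}$. Conditions of this
kind go back to \cite{ES}. The next lemma is deterministic. It is a two-sign,
lattice relative of Lieb's separation argument for jellium, see \cite{RNS}. For
separation in the continuum at logarithmically low temperature, see \cite{AR}.

\begin{lemma}\label{det}
There are absolute constants $\delta,c\in(0,1)$ with the following property. Let
$0<f\le\delta$, let $q=f-\Delta\Phi$ be integer valued, and let $\Phi$ be
$\delta$-stable. If $q_0\ne0$, then $q_0=1$ and $q_y=0$ for $0<|y|\le cf^{-1/2}$.
Moreover, in that case,
\begin{equation}\label{Psib}
|\Phi(y)-\Phi(0)+a(y)|\le C\qquad\text{for }|y|\le cf^{-1/2}/2\;.
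\end{equation}
\end{lemma}

\begin{proof}
In the region of stability, the choice $\rho=\delta_y-\delta_x$ gives
\begin{equation}\label{dip}
|\Phi(x)-\Phi(y)|\le a(x-y)+\delta\;.
\end{equation}
Applied to neighbors, this yields $|q_x|\le1$. For a charge $q_x=\sigma=\pm1$ put
$\Psi_x(y)=\sigma[\Phi(y)-\Phi(x)]+a(y-x)$. Then
\begin{equation}\label{Psi}
\Psi_x\ge-\delta\;,\qquad\Psi_x(x)=0\;,\qquad
\Delta\Psi_x(y)=\sigma f-\sigma q_y\one\{y\ne x\}\;.
\end{equation}
Let $d(x)$ be the distance from $x$ to the nearest other charge.

Suppose that no choice of $\delta,c$ guarantees $d(0)>cf^{-1/2}$. Then there is a
sequence of examples with $f\le\delta\to0$ and $fd(0)^2\to0$. Start from $x=0$.
Whenever a charge $x'$ satisfies $|x'-x|\le f^{-1/4}d(x)$ and $d(x')<d(x)/2$,
replace $x$ by $x'$. The process stops at distance $o(f^{-3/4})$ from the origin,
well inside the region of stability. For the final $x$, with $d=d(x)$, we have
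$fd^2\to0$, and every charge within distance $f^{-1/4}d$ of $x$ is at distance at
least $d/2$ from the others. Along a subsequence one of two cases occurs.

\emph{First case: $d\to\infty$.} On the disc $|y-x|\le3d$, the function
$$
g(y)=\Psi_x(y)+\delta+\tfrac f4\big(9d^2-\sigma|y-x|^2\big)
$$
is nonnegative, and it is harmonic except at the charges other than $x$. Also
$g(x)\to0$. Let $x'$ be a charge nearest to $x$. A Harnack chain of bounded length
shows that $g\to0$ uniformly on the annulus $d/20\le|y-x'|\le d/4$. By the gradient
estimate, the flux of $\nabla g$ out of the square of side $d/5$ centered at $x'$
tends to zero. But this flux is $-\sigma q_{x'}=\pm1$.

\emph{Second case: $d$ is bounded.} Centering at $x$ and passing to a limit, we
obtain a potential on $\Z^2$ with $f=0$ and at least two charges, such that
$\En(\rho)\ge0$ whenever $\|\rho\|_1\le4$.

We claim that, if \eqref{dip} holds with $f=\delta=0$ and there are at least two
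charges, then every site is charged. Note that $|\nabla\Phi|=1/4$ on the four
edges at a charged site. Let $x$ be charged. By \eqref{Psi}, $\Psi_x$ vanishes at
the neighbors of $x$. Suppose that $y\neq x$ is an uncharged zero of $\Psi_x$, and
let $y'\ne x$ be a neighbor of $y$. Then $\Psi_x(y')=0$, because $\Psi_x$ is
nonnegative and harmonic at $y$. By \eqref{strict}, $|\Phi(y)-\Phi(y')|<1/4$, so
$y'$ is uncharged too. As $\Z^2\setminus\{x\}$ is connected, $x$ would be the only
charge. Hence all the neighbors of $x$ are charged, which proves the claim.

Adjacent charges have opposite signs. Take neighbors with $q_x=1$ and $q_y=-1$.
Then $\rho=\delta_y-\delta_x$ has $\En(\rho)=0$. The potential $\Phi-a*\rho$ has
charges $q+\rho$, and its energy differences are
$\En(\rho+\rho')-\En(\rho)$. So it also satisfies \eqref{dip} with $\delta=0$. It
has exactly two uncharged sites, which contradicts the claim.

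This fixes $c$. Decrease $\delta$ so that $\delta<c^2/4$. If $q_0=-1$, then
$\Psi_0(y)+f|y|^2/4$ is harmonic on $|y|\le cf^{-1/2}$, zero at the origin, and at
least $c^2/4-\delta>0$ on the outer boundary. This is impossible, so $q_0=1$. Now
$\Psi_0(y)+\delta+(c^2-f|y|^2)/4$ is nonnegative and harmonic on the same disc,
and Harnack's inequality gives \eqref{Psib}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{freeze}]
Let $\SSS$ be the event that $\Phi$ is $\delta$-stable. It involves at most
$Cf^{-8}$ functions $\rho$. By \eqref{tail} and \eqref{window},
\begin{equation}\label{p}
p:=\PP(\SSS^c)\le Cf^{-8}z^{-24}e^{-\beta\delta/2}\le e^{-\beta\delta/4}\;.
\end{equation}
On $\SSS$ we apply Lemma \ref{det}.
\end{proof}

\section{Sliding of the Charges}\label{s7}
We prove Theorem \ref{slide}. Since $\Upsilon\ge0$, it suffices to bound its
diagonal entries. We treat $\Upsilon_{11}$; the other entry is handled
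identically. Set
$$
M=\lceil30\ln(1/f)\rceil\;,\qquad r=cf^{-1/2}/4\;.
$$
We call a quantity \emph{negligible} if it is $O(f^{20})$, and write $\simeq$ for
equality up to negligible terms. By \eqref{p} and \eqref{window}, any quantity
bounded by
\begin{equation}\label{negl}
f^{-C}\,e^{CM+C\beta fM^3}\,p^{1/4}
\end{equation}
is negligible when $C_0$ is large.

Let $n_x$ be the indicator that $q_x=1$ and $q_y=0$ for $0<|y-x|\le r$. By Lemma
\ref{det} and \eqref{qmom},
\begin{equation}\label{nq}
\|n_0-q_0\|_{L^2}\le Cp^{1/4}\;,\qquad
\EE|q_0q_y|\le Cp^{1/2}\quad\text{for }0<|y|\le4r\;.
\end{equation}
Since $\EE[q_0]=f$, both $\EE[n_0]$ and $\EE[q_0^2]$ equal $f+O(p^{1/4})$.

\subsection{A Variational Bound}
Our substitute for the derivative in direction $e_1$ is
\begin{equation}\label{D}
D=\sum_{j=1}^M\frac{(-1)^{j-1}}j\nabla_1^j\;,\qquad
Dg(x)=\sum_{m=0}^M\alpha_m\,g(x+me_1)\;.
\end{equation}
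It is the exact derivative on polynomials of degree at most $M$. So
$\sum\alpha_m=0$ and $\sum m\alpha_m=1$. Also $\sum|\alpha_m|\le2^{M+1}$.

Let $b_x^m$ be the unit flow along the segment from $x+me_1$ to $x$, and let
$d_x^m=\Pi_Rb_x^m$. Adding $d_x^m$ to $E$ moves a unit charge from $x$ to
$x+me_1$. We have $d_x^{m+n}=d_x^n+d^m_{x+ne_1}$, and the first components of
$d_x^m$ sum to $-m$.

Let $\Lambda$ be an $L$-block. Let $\Lambda'$ be the set of $x\in\Lambda$ for
which $d_x^0,\dots,d_x^M$ are supported on interior edges of $\Lambda$. Define
$$
\psi=\sum_{x\in\Lambda'}\sum_{m=0}^M\alpha_m\psi_{x,m}\;,\qquad
\psi_{x,m}(E)=n_x(E-d_x^m)\,e^{-\HH(E;-d_x^m)}\;.
$$
Let $Q$ be the first component of $P_\Lambda-\EE[P_\Lambda|\FF_\Lambda]$. By
\eqref{cm}, $\EE[Q\psi_{x,m}]=\EE[(Q-m)n_x]$. Hence
$\EE[Q\psi]=-|\Lambda'|\,\EE[n_0]$, and the Cauchy-Schwarz inequality gives
\begin{equation}\label{CR}
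\Upsilon_{11}\le\beta-\beta^2\,\frac{\EE[n_0]^2}{I_R}\;,\qquad
I_R:=\lim_{L\to\infty}L^{-2}\,\EE[\psi^2]\;.
\end{equation}
This is a discrete form of the classical Bogoliubov inequality, \cite{Me}. We
shall show that $I_R$ exists and that
\begin{equation}\label{goal}
\lim_{R\to\infty}I_R\simeq\beta f^2\;.
\end{equation}
Then $\Upsilon_{11}\le C\beta f^{18}\le Cf^{17}$, and Theorem \ref{slide} follows.

\subsection{Computation of $I_R$}
The computation is a discrete Bochner identity, in the spirit of \cite{BCDP}. If
$\psi_{x,m}\ne0$, the only charge of $E$ within distance $r$ of $x$ is a unit
charge at $x+me_1$. There are three kinds of terms
$\EE[\psi_{x,m}\psi_{y,n}]$.

\emph{The same charge: $x+me_1=y+ne_1$.} By translation we may assume that
$x=ne_1$ and $y=me_1$. Shifting $E$ by $d_0^{m+n}$ in \eqref{cm}, the term becomes
$\EE[\chi_{mn}e^{F_0^R(m,n)}]$, where
\begin{align*}
\chi_{mn}&=n_{ne_1}(E+d_0^n)\;n_{me_1}(E+d_0^m)\;,\\
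F^R_0(m,n)&=\HH(E;d_0^{m+n})-\HH(E;d_0^m)-\HH(E;d_0^n)\;.
\end{align*}
If $\chi_{mn}=1$, then $q_0=1$ and there is no other charge within distance $r-M$.
So the terms proportional to $\mu$ vanish. On $\SSS$ we have $\chi_{mn}=q_0$.

\emph{Distant charges: $|x-y|>r+M$.} Shift $E$ by $d_x^m+d_y^n$. Neither move
affects the indicator of the other charge, and $\HH$ is quadratic. The term
becomes $\EE[n_xn_y]\,e^{\beta(d_x^m,d_y^n)}$.

\emph{The remaining terms.} These vanish unless $r-M<|x-y|\le r+M$. After the same
shift, the indicators force $q_x=q_y=1$. So each term is at most
$p\,e^{\beta(d_x^m,d_y^n)}$.

For $y\neq0$ put $F^R_y(m,n)=\beta(d_0^m,d_y^n)$. For a function $G$ on
$\{0,\dots,M\}^2$ write $[G]=\sum_{m,n}\alpha_m\alpha_nG(m,n)$. At fixed $R$,
$F_y^R=0$ and $[e^{F_y^R}]=0$ for large $|y|$. So the limit in \eqref{CR} exists,
and
\begin{equation}\label{IR}
I_R=\sum_{m,n}\alpha_m\alpha_n\EE\big[\chi_{mn}e^{F_0^R(m,n)}\big]
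+\sum_{|y|>r+M}\EE[n_0n_y]\,\big[e^{F^R_y}\big]+I_R'\;,
\end{equation}
where $I'_R$ collects the terms of the third kind.

As $R\to\infty$, $F^R_y(m,n)$ converges in $\ell^2$, as a function of $y$, to
$$
F_y(m,n)=-\beta\big\{a(y+(n-m)e_1)-a(y+ne_1)-a(y-me_1)+a(y)\big\}\;.
$$
For $|y|>r-M$ we have $|F_y|\le C\beta fM^2$. So the limit of $I'_R$ is
negligible.

\subsection{Linearization}
The map $F\mapsto e^F-1-F$ is continuous from $\ell^2$ to $\ell^1$. So we may let
$R\to\infty$ in the nonlinear part of the second sum in \eqref{IR}. By
\eqref{harm2}, $F_y$ satisfies the hypotheses of Lemma \ref{fd} with
$\gamma=C\beta/|y|^2$. The condition $\gamma N^2\le M$ of that lemma holds because
$\beta fM\le C/C_0$; this is where the full upper bound in \eqref{window} is used.
Hence
\begin{equation}\label{lin1}
\sum_{|y|>r+M}\Big|\big[e^{F_y}\big]-[F_y]\Big|\le C\beta^2fM^4e^{-M}\simeq0\;.
\end{equation}

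Next consider the first sum in \eqref{IR}. Let $\Psi(y)=\Phi(y)-\Phi(0)+a(y)$ and
$$
F_0(m,n)=\beta\big\{\Psi((m+n)e_1)-\Psi(me_1)-\Psi(ne_1)\big\}\;.
$$
On $\{\chi_{mn}=1\}$ we have $\Delta\Psi=f$ in the disc of radius $r/2$. By
\eqref{harm}, there $|F_0|\le C\beta fM^2(1+\Psi^*)$, where
$\Psi^*=\max_{|y|\le r}|\Psi(y)|$. From \eqref{tail} we get
$\EE[e^{\beta\Psi^*/2}]\le e^{C\beta M}$. As $fM^2$ is small, Jensen's inequality
gives
\begin{equation}\label{expm}
\EE\big[\chi_{mn}\,e^{4|F_0(m,n)|}\big]\le e^{C\beta fM^3}\;.
\end{equation}
The flows $d_0^m$ for two values of $R$ differ by a divergence-free flow. By
\eqref{gauss}, on $\{\chi_{mn}=1\}$ the difference $F_0^R-F_0$ coincides with a
Gaussian variable whose mean and variance tend to zero. By H\"older's inequality
we may replace $F_0^R$ by $F_0$ in the limit.

By \eqref{expm} and \eqref{negl}, the event $\SSS^c$ contributes a negligible
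amount. On $\SSS\cap\{q_0=1\}$, the bounds \eqref{Psib} and \eqref{harm2} allow us
to use Lemma \ref{fd} with $\gamma=C\beta f$. It gives
$[e^{F_0}]\simeq[F_0]=\beta D^2\Psi(0)$. Restoring $\SSS^c$ is again negligible,
because $\|D^2\Psi(0)\|_{L^2}\le e^{CM}$. Together with \eqref{lin1}, this yields
\begin{equation}\label{lin}
\lim_{R\to\infty}I_R\simeq\beta\,\EE\big[q_0D^2\Psi(0)\big]
+\lim_{R\to\infty}\sum_{|y|>r+M}\EE[n_0n_y]\,[F_y^R]\;.
\end{equation}

\subsection{Cancellation of the Internal Forces}
Let $\nu$ be the spectral measure of $q$, so that
$\EE[q_0q_y]=\int e^{iky}\,d\nu(k)$. Since $q-f$ is the divergence of a stationary
flow, $\nu(\{0\})=f^2$. Let $\hat D(k)$ and $\lambda(k)$ be the symbols of $D$ and
$-\Delta$, and let $dk$ be the normalized Lebesgue measure on $[-\pi,\pi]^2$. By
the construction of $\Phi$,
\begin{equation}\label{diag}
\EE\big[q_0D^2\Psi(0)\big]=\int_{k\ne0}\frac{\operatorname{Re}\hat D^2}\lambda\,d\nu
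-f\int\frac{\operatorname{Re}\hat D^2}\lambda\,dk\;.
\end{equation}

The kernel $K_R(y)=\sum_{m,n}\alpha_m\alpha_n(d_0^m,d_y^n)$ equals
$\beta^{-1}[F_y^R]$ for $y\ne0$. Its symbol is bounded by $e^{CM}$, uniformly in
$R$. The symbol equals $1$ at $k=0$, and tends to $|\hat D|^2/\lambda$ elsewhere.
By \eqref{nq}, we can extend the sum in \eqref{lin} to all $y$, subtract the term
$y=0$, and replace $n$ by $q$, with a negligible error. So the second term of
\eqref{lin} is, up to a negligible error,
\begin{equation}\label{off}
\beta f^2+\beta\int_{k\ne0}\frac{|\hat D|^2}\lambda\,d\nu
-\beta f\int\frac{|\hat D|^2}\lambda\,dk\;.
\end{equation}

Now $|\hat D|^2+\operatorname{Re}\hat D^2=2(\operatorname{Re}\hat D)^2$. For a true
derivative this would be zero, expressing that the internal forces sum to zero.
Here $\operatorname{Re}\hat D=O(|k|^{M+1})$. Thus
$2(\operatorname{Re}\hat D)^2/\lambda$ is continuous and vanishes at $k=0$. It is
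the symbol of $\kappa=-\frac12(D+D^*)^2a$. Inserting \eqref{diag} and \eqref{off}
in \eqref{lin},
$$
\lim_{R\to\infty}I_R\simeq\beta f^2+\beta\kappa(0)\big(\EE[q_0^2]-f\big)
+\beta\sum_{y\ne0}\kappa(y)\,\EE[q_0q_y]\;.
$$
Since $|\kappa|\le e^{CM}$, the term with $\kappa(0)$ and the terms with
$0<|y|\le4r$ are negligible by \eqref{nq}. The terms with $|y|>4r$ are negligible
by \eqref{kappa}. This proves \eqref{goal}, and with it Theorem \ref{slide}. \qed

\appendix
\section{Finite Differences}
Let $g$ be harmonic in a disc of radius $s$, with oscillation at most $A$ there.
Iterating the gradient estimate on $j$ nested discs gives
\begin{equation}\label{harm}
|\nabla_1^jg|\le A\,(Cj/s)^j\qquad\text{in the disc of radius }s/2\;,\quad
1\le j\le s/C\;.
\end{equation}
Put $N=e^{25}M$. For $s\ge r/4$ and small $f$ we have $MN\ll s$, and \eqref{harm}
implies
\begin{equation}\label{harm2}
|\nabla_1^jg|\le CA\,s^{-2}N^{2-j}\;,\qquad2\le j\le2M\;.
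\end{equation}
In Sec.\ \ref{s7} these bounds are applied to $\Psi(y)-f|y|^2/4$ near the origin,
and to $a$ in the disc of radius $|y|/2$ about $y$. In the latter case $A\le C$.

The operator $(D+D^*)^2$ annihilates polynomials of degree $M$ in $x_1$. It has
range $2M$ and $\ell^1$ norm at most $4^{M+2}$. On an interval of length $4M$, a
function differs from its Newton polynomial of degree $M$ by at most
$\binom{4M}{M+1}$ times the maximum of its difference of order $M+1$. By
\eqref{harm},
\begin{equation}\label{kappa}
\big|(D+D^*)^2a(y)\big|\le(CM/|y|)^{M+1}\qquad\text{for }|y|\ge r\;.
\end{equation}

The last lemma is an approximate chain rule for $D$.

\begin{lemma}\label{fd}
Let $F(m,n)$, $0\le m,n\le M$, vanish when $mn=0$. Suppose that $\gamma N^2\le M$
and
$$
|\nabla_m^i\nabla_n^jF(0,0)|\le\gamma N^{2-i-j}\qquad\text{for }1\le i,j\le M\;.
$$
Then $\big|[e^F]-[F]\big|\le C\gamma^2M^4e^{-M}$.
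\end{lemma}

\begin{proof}
The function $F$ is the restriction of the polynomial
$$
P(s,t)=\sum_{i,j=1}^M\nabla_m^i\nabla_n^jF(0,0)\binom si\binom tj\;.
$$
For complex $s$ with $|s|=N$ we have $|\binom si|\le(2N)^i/i!$. Hence
$|P|\le(e^2-1)^2\gamma N^2\le41\gamma N^2$ on $|s|=|t|=N$. Since $st$ divides $P$,
$$
e^P-1-P=\sum_{i,j\ge2}c_{ij}s^it^j\;,\qquad
|c_{ij}|\le(41\gamma N^2)^2e^{41M}N^{-i-j}\;,
$$
by Cauchy's estimate. The sum $\sum_m\alpha_mm^i$ vanishes for $2\le i\le M$, and
its modulus is always at most $2^{M+1}M^i$. Therefore
$$
\big|[e^F]-[F]\big|\le(41\gamma N^2)^2e^{41M}\,4^{M+1}
\Big(\sum_{i>M}e^{-25i}\Big)^2\le C\gamma^2M^4e^{-M}\;.\qedhere
$$
\end{proof}

\end{document}
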